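\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Smoothness of the density of states of Random Schr\"odinger Operators at all energies}
\author{Claude}
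\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the integrated density of states of alloy type Random Schr\"odinger operators on $L^2(\RR^d)$, and of the Anderson model on $\ell^2(\ZZ^d)$, is infinitely differentiable on the whole real line whenever the single site distribution has a compactly supported density of bounded variation. This includes the uniform distribution. The dimension and the strength of the disorder are arbitrary, and localization is not assumed. In the continuum a magnetic field is allowed, and the non-negative single site potentials need not satisfy any covering condition. For the Anderson model with Gaussian potential we show that the density of states is analytic in a strip, in every dimension and at every disorder.
\end{abstract}

\section{Introduction}

When the coupling constants of a Random Schr\"odinger operator are independent and have a bounded density, the Integrated Density of States (IDS) is locally Lipschitz. This is due to Wegner \cite{W} on the lattice and to Combes-Hislop-Klopp \cite{CHK} in the continuum. Its derivative, the density of states (DOS), is expected to be smooth, even at a mobility edge. In dimension $d\ge2$, however, the proofs of smoothness known to us either work in a regime of localization or use special properties of the Cauchy distribution.

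In Theorems \ref{thm:disc} and \ref{thm:cont} we prove smoothness without these restrictions, for the operators
\begin{equation}\label{cont}
H^\omega=H_0+\sum_{n\in\ZZ^d}\omega_nu_n,\qquad u_n=u(\cdot-n)\ge0,
\end{equation}
on $L^2(\RR^d)$, with $H_0=(-i\nabla+A)^2+V_0$, and
\begin{equation}\label{disc}
h^\omega=\Delta+V_0+\sum_{n\in\ZZ^d}\omega_nP_n
\end{equation}
on $\ell^2(\ZZ^d)$. In \eqref{disc}, $\Delta$ is the adjacency operator and $P_n$ is the projection onto $\delta_n$. If the single site distribution (SSD) has a compactly supported density of bounded variation, we show that the IDS belongs to $C^\infty(\RR)$. Theorem \ref{thm:gauss} gives analyticity for \eqref{disc} with Gaussian SSD. We work with the functions
\begin{equation}\label{ids}
\cN(E)=\EE\tr\big(\chi E_{H^\omega}((-\infty,E])\chi\big),\qquad
\cN(E)=\EE\ip{\delta_0}{E_{h^\omega}((-\infty,E])\delta_0},
\end{equation}
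where $E_H(\cdot)$ is the spectral measure of $H$. In the $\ZZ^d$-ergodic case, with $\chi$ the indicator of a unit cube, these are the Pastur-Shubin formulas for the IDS.

The closest earlier work is that of Dolai-Krishna-Mallick \cite{DKM}. They proved that $\cN\in C^{m-1}(J)$ for \eqref{cont} under three assumptions: fractional moments of the resolvent decay exponentially on the interval $J$; the complete covering condition $\sum u_n=1$ holds; and the single site density has a H\"older continuous $m$-th derivative. They also proved a discrete analogue. We remove the first two assumptions and obtain all derivatives from a density which need not be continuous.

For the one dimensional Anderson model, Simon-Taylor \cite{ST} discovered that $\cN$ is $C^\infty$ for many rough distributions, including the uniform one. Campanino-Klein \cite{CK} extended this and gave conditions for analyticity. On $\ZZ^d$ at large disorder, analyticity was proved by Constantinescu-Fr\"ohlich-Spencer \cite{CFS}, local analyticity by Kaminaga-Krishna-Nakamura \cite{KKN}, and differentiability by Bovier-Campanino-Klein-Perez \cite{BCKP}. More recent results at large disorder are those of Dolai-Krishna \cite{DK} and Kaminaga \cite{Ka} on the Bethe lattice, and of Disertori-Fresta-Schonlau \cite{DFS} for correlated potentials.

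At arbitrary disorder, the Cauchy distribution is exactly solvable; see Lloyd \cite{L} and Kirsch-Krishna \cite{KK}. Dolai \cite{D} treated convolutions with it, and Acosta-Klein \cite{AK} treated distributions close to it on the Bethe lattice. Fischer-Hasler \cite{FH} study a different question, namely continuity bounds that are uniform as the disorder tends to zero. Our constants are not uniform in that limit.

The idea of the proof is as follows. Up to sign, a diagonal matrix element of the resolvent is a function $F(w)$ of the complexified couplings with $\Im F\ge0$ on a product of upper half-planes. At $w_n=\omega_n+i\eta$ the Schwarz lemma gives $|\partial_jF|\le\eta^{-1}\Im F$. We show that averaging over a block of $m$ sites around $j$ improves this by the factor $m^{-10}$. When the couplings in the block are moved well into the upper half-plane, the block absorbs waves before they reach $j$, so $\partial_jF$ is very small. Schwarz reflection brings this smallness back to the real axis. The error in the reflection is controlled by $\Im F$ on the real axis, which is the quantity we are comparing with.

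The improved inequality says that a certain linear functional preserves the sign of $\Im F$. Such functionals can be applied in all blocks of a tiling at once, with no loss depending on the volume. This replaces the use of localization in \cite{DKM}. There are $m$ translates of the tiling, and the gain $m^{-10}$ exceeds the cost of combining them.

Several ingredients are borrowed. Exchanging a shift of the energy for a shift of all couplings is the starting point of \cite{W,DKM}. Complex translation of the couplings appears in \cite{L,CFS}. That several rough variables together produce more smoothness than one is the insight of \cite{ST}. Unique continuation is used in place of a covering condition in \cite{CHK}.

Section 2 proves a general theorem from two local estimates on the free operator. Section 3 applies it to the discrete case and treats the Gaussian distribution, and Section 4 applies it to the continuous case. Three lemmas of classical analysis are proved in the Appendix.

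\section{Some Preliminary Results}

In this section $H^\omega$ has the form \eqref{cont} on $L^2(X)$, where $X=\RR^d$ or $\ZZ^d$ and $H_0$ is self-adjoint. We write $|x|$ for the maximum norm, $\Lambda_r(n)=\{x:|x-n|\le r\}$, $\|\psi\|_\Lambda=\|1_\Lambda\psi\|$, $U=\sum_nu_n$ and $\one=(1,\dots,1)$. The letters $n,n',j$ denote lattice points. The \emph{shells} around $n$ are the disjoint sets
\[
S_q(n)=\{n'\in\ZZ^d:|n'-n|\in\{2q,2q+1\}\},\qquad q\ge1.
\]

\begin{hypothesis}\label{hyp:random}
The $\omega_n$ are independent. For some $K\ge1$, each has a density $\rho_n$ supported in $[-K,K]$ whose total variation on $\RR$ is at most $K$.
\end{hypothesis}

\begin{hypothesis}\label{hyp:local}
The function $u\ge0$ is bounded and supported in $\Lambda_R(0)$, with $R\ge1$ an integer. Given an integer $Q\ge1$ and $K_1,\kappa>0$, put $R'=2Q+R+2$. Then there is $C$ such that the following hold for all $n$, all $\psi\in D(H_0)$ and all complex potentials $V$ with $|V|\le K_1$.
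\begin{enumerate}
\item For $1\le q\le Q$,
\begin{equation}\label{uc}
\|\psi\|^2_{\Lambda_1(n)}\le C\sum_{n'\in S_q(n)}\ip{\psi}{u_{n'}\psi}
+C\|(H_0+V)\psi\|^2_{\Lambda_{R'}(n)}+\kappa\|\psi\|^2_{\Lambda_{R'}(n)}.
\end{equation}
\item If $r\ge1$ is an integer, $(H_0+V)\psi=0$ on $\Lambda_{r+1}(n)$ and $\Im V$ does not change sign there, then
\begin{equation}\label{flux}
\int_{\Lambda_r(n)}|\Im V|\,|\psi|^2\le C\|\psi\|^2_{\Lambda_{r+1}(n)\setminus\Lambda_{r-1}(n)}.
\end{equation}
\end{enumerate}
\end{hypothesis}

\begin{theorem}\label{thm:general}
Assume Hypotheses \ref{hyp:random} and \ref{hyp:local}. For every compactly supported $\phi\in L^2(X)$, the measure $\EE\ip{\phi}{E_{H^\omega}(\cdot)\phi}$ has a density in $C^\infty(\RR)$.
\end{theorem}

The proof occupies the rest of the section; its main step is Theorem \ref{thm:block}. Fix $\phi$ with $\|\phi\|=1$, an integer $p\ge100d^2$, and $Q=4p+17$. All statements below are for sufficiently small $\eta>0$, and the constants $c,C>0$ do not depend on $\eta$. The constants and the threshold for $\eta$ are uniform when a real potential from a bounded subset of $L^\infty$ is added to $H_0$, since this only changes $K_1$. Set
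\[
\lambda=\log(1/\eta),\qquad \ell=\lambda^{1/(2d)},\qquad L=\lceil\lambda^2\rceil,\qquad m=(4L+1)^d.
\]
The \emph{block} with centre $j$ is $B=\Lambda_{2L}(j)\cap\ZZ^d$. It has $m$ sites, and its \emph{core} is $\cC=\Lambda_{L+R'}(j)$. The functions $u_n$ with $n\notin B$ vanish on $\cC$. We use the weights $\beta_n=e^{-|n-j|/\ell}$. The scales have been chosen so that
\begin{equation}\label{scales}
\sum_n\beta_n\le C\ell^d,\qquad e^{C\ell^d}=\eta^{-o(1)},\qquad e^{-2L/\ell}\le\eta,\qquad m\le C\ell^{4d^2}.
\end{equation}
For positive numbers $(y_n)_{n\in B\setminus\{j\}}$ define
\[
[y]=\min_{n\in\Lambda_L(j)}\ \max_{q\le Q,\ j\notin S_q(n)}\ \min_{n'\in S_q(n)}\ y_{n'}/\beta_{n'}^2 .
\]
Taking $n=j$ shows that $[y]\le C\max y_n$. Let
\[
\cW=\{w\in\CC^B:\ |w_n|<4K\text{ for all }n,\ \ \Im w_n>0\text{ for }n\ne j\},
\]
and for $w\in\cW$ put
\[
s(w)=[\Im w],\qquad Y=\eta1_{\cC}+\sum_{n\in B\setminus\{j\}}(\Im w_n)u_n,\qquad V_w=i\eta+\sum_{n\in B}w_nu_n.
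\]
The first lemma compares the mass of $\psi$ at the centre with the absorption $\ip{\psi}{Y\psi}$ in the block.

\begin{lemma}\label{lem:absorb}
There is $c_0>0$ with the following properties. Let $w\in\cW$, $s=s(w)$, $V\in\{V_w,\overline{V_w}\}$ and $\psi\in D(H_0)$. Then $c_0s\le1$ and
\begin{equation}\label{obs}
c_0s\ip{\psi}{u_j\psi}\le\tfrac12\ip{\psi}{Y\psi}+\|(H_0+V)\psi\|_\cC^2 .
\end{equation}
If moreover $\Im w_j>0$ and $(H_0+V)\psi=0$ on $\cC$, then
\begin{equation}\label{shield}
\ip{\psi}{u_j\psi}\le\tfrac14\gamma(w)\ip{\psi}{Y\psi},\qquad \gamma(w):=\frac{e^{-c_0s\ell}}{c_0s}.
\end{equation}
\end{lemma}

\begin{proof}
For each $n\in\Lambda_L(j)$ use \eqref{uc} with a shell on which $\Im w_{n'}\ge s\beta_{n'}^2$. Multiply by $s\beta_n^2$ and sum. We have
\[
\sum_{n\in\Lambda_L(j)}\beta_n^21_{\Lambda_{R'}(n)}\le C'\sum_{n\in\Lambda_L(j)}\beta_n^21_{\Lambda_1(n)}+C'e^{-2L/\ell}1_\cC
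\]
with $C'=C'(d,R')$. For small $\kappa$, the contribution of the first sum on the right is absorbed in the left side of the summed inequality. Since $e^{-2L/\ell}\le\eta$ and $s\le C$, we get
\begin{equation}\label{obs2}
s\|\psi\|^2_{\Lambda_\ell(j)}\le C\ip{\psi}{Y\psi}+C\|(H_0+V)\psi\|_\cC^2,
\end{equation}
which implies \eqref{obs}.

For \eqref{shield}, let $\Sigma(r)=\|\psi\|_{\Lambda_r(j)}^2$, and let $r$ be a positive integer with $r'=r+R'+1\le\ell$. Sum \eqref{uc} over $n\in\Lambda_r(j)$, where the weights are bounded below, and apply \eqref{flux}. For small $\kappa$,
\[
s\Sigma(r)\le C\int_{\Lambda_{r+R'}(j)}|\Im V||\psi|^2+\frac s2\Sigma(r')\le C\big(\Sigma(r')-\Sigma(r)\big)+\frac s2\Sigma(r').
\]
Hence $\Sigma(r)\le e^{-cs}\Sigma(r')$. Iteration gives $\Sigma(R)\le Ce^{-cs\ell}\Sigma(\ell)$, and \eqref{obs2} completes the proof.
\end{proof}

We turn these estimates into properties of functions of $w$. Let
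\[
\Omega=(\CC^+)^B\cup\{w\in\cW:\Im w_j>-c_0s(w)\}.
\]
Let $\cP^0$ be the class of holomorphic functions $F$ on the open set $\Omega$ with $\Im F\ge0$. Let $\cP$ consist of those $F\in\cP^0$ for which
\begin{equation}\label{classP}
|\partial_jF(w)|\le\gamma(w)\Im F(w),\qquad w\in\cW\cap(\CC^+)^B,
\end{equation}
where $\partial_j=\partial/\partial w_j$. A \emph{functional} is a finite sum of maps $F\mapsto\int\partial_j^kF\,d\mu$, with $\mu$ a complex measure of compact support in $\Omega$. A functional $\cT$ is \emph{positive} on a class if $\Im\cT F\ge0$ for all $F$ in that class.

\begin{lemma}\label{lem:tensor}
Let $B_0,\dots,B_{n_0}$ be disjoint blocks, and suppose that $\phi$ vanishes on the cores of $B_1,\dots,B_{n_0}$. Fix $w_n=\omega_n+i\eta$ outside these blocks. Then
\[
F(w)=i-\Big\langle\phi,\Big(H_0+i\eta+\sum_nw_nu_n\Big)^{-1}\phi\Big\rangle
\]
is holomorphic on $\prod_\alpha\Omega_\alpha$. Let $\cT_\alpha$ be a functional in the variables of $B_\alpha$. If $\cT_0$ is positive on $\cP^0$ and the others are positive on $\cP$, then $\Im(\cT_0\otimes\dots\otimes\cT_{n_0})F\ge0$.
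\end{lemma}

\begin{proof}
Call a functional \emph{elementary} if it is an evaluation at a point of $\Omega$, or if it has the form $F\mapsto(1+\zeta\partial_j)F(w)$ with $w\in\cW\cap(\CC^+)^B$ and $|\zeta|\gamma(w)\le1$. A holomorphic function lies in $\cP$ exactly when every elementary functional gives it a non-negative imaginary part. We first assume that $\cT_0$ is an evaluation and that the other $\cT_\alpha$ are elementary. Let $w$ be the point involved, and let $\mathcal I$ be the set of $\alpha$ for which $\cT_\alpha$ has the second form.

For $\alpha\in\mathcal I$, let $\mathcal S_\alpha^+$ and $\mathcal S_\alpha^-$ be the spaces of $\psi\in D(H_0)$ that solve $(H_0+V_w)\psi=0$, respectively $(H_0+\overline{V_w})\psi=0$, on $\cC_\alpha$. By \eqref{shield},
\[
|\ip{\psi_-}{u_{j_\alpha}\psi_+}|\le\tfrac14\gamma_\alpha\|Y_\alpha^{1/2}\psi_-\|\,\|Y_\alpha^{1/2}\psi_+\|,\qquad\psi_\pm\in\mathcal S_\alpha^\pm .
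\]
The Riesz representation theorem gives a contraction $Z_\alpha$ such that $X_\alpha=\frac12Y_\alpha^{1/2}Z_\alpha Y_\alpha^{1/2}$ satisfies
\begin{equation}\label{replace}
\ip{\psi_-}{u_{j_\alpha}\psi_+}=\tfrac12\gamma_\alpha\ip{\psi_-}{X_\alpha\psi_+},\qquad\psi_\pm\in\mathcal S_\alpha^\pm .
\end{equation}
Functions in the ranges of $X_\alpha$ and $X_\alpha^*$ vanish on all the other cores. For $|z_\alpha|\le1$ put
\[
\cL=H_0+i\eta+\sum_nw_nu_n+\sum_{\alpha\in\mathcal I}z_\alpha X_\alpha .
\]
Use $|\ip{\psi}{X_\alpha\psi}|\le\frac12\ip{\psi}{Y_\alpha\psi}$ for $\alpha\in\mathcal I$, and use \eqref{obs} in the blocks with $\Im w_{j_\alpha}\le0$, none of which is in $\mathcal I$. This gives
\[
\Im\ip{\psi}{\cL\psi}\ge\tfrac\eta2\|\psi\|^2-\|\cL\psi\|^2,
\]
and the same inequality for $-\cL^*$. So $\cL$ is invertible, and $F(w,z)=i-\ip{\phi}{\cL^{-1}\phi}$ is holomorphic with $\Im F(w,z)\ge0$. The case $\mathcal I=\emptyset$ proves the first assertion.

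Let $\alpha\in\mathcal I$. If $z_\alpha=0$ and the variables of $B_\alpha$ have their given values, then $\cL^{-1}\phi\in\mathcal S_\alpha^+$ and $(\cL^*)^{-1}\phi\in\mathcal S_\alpha^-$, whatever the values of the other variables. By \eqref{replace}, $\partial_{j_\alpha}F=\frac12\gamma_\alpha\partial_{z_\alpha}F$ there. This identity may be differentiated in the variables of the other blocks. With normalized measure $dz$ on the torus $\{|z_\alpha|=1\}$, we obtain
\[
\prod_{\alpha\in\mathcal I}(1+\zeta_\alpha\partial_{j_\alpha})F(w)
=\prod_{\alpha\in\mathcal I}\big(1+\tfrac12\zeta_\alpha\gamma_\alpha\partial_{z_\alpha}\big)F(w,0)
=\int F(w,z)\prod_{\alpha\in\mathcal I}\big(1+\Re(\zeta_\alpha\gamma_\alpha\bar z_\alpha)\big)\,dz .
\]
The last product is non-negative, so the lemma holds for elementary functionals.

Now replace the elementary functionals by $\cT_1,\cT_2,\dots$, one at a time. At stage $\alpha$, apply the current functionals in all other blocks. By the preceding stage, the resulting function of the variables of $B_\alpha$ lies in $\cP$, so $\cT_\alpha$ may be applied. At the end we have a function in $\cP^0$ of the variables of $B_0$, and we apply $\cT_0$.
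\end{proof}

We next average over one block, and write $\EE_\eta F=\EE F(\omega+i\eta\one)$. By the coarea formula, the set $\{\rho_n>t\}$ is for almost every $t$ a finite union of intervals, up to a null set. The number of these intervals has integral at most $K/2$ in $t$. Hence $\omega_n$ can be realized as a uniformly distributed point of a random interval $I_n\subset[-K,K]$ with
\begin{equation}\label{layer}
\EE|I_n|^{-1}\le K/2 .
\end{equation}
For $n\ne j$ we therefore write
\[
\omega_n=\Psi_n(\theta_n),\qquad\Psi_n(\theta)=\operatorname{mid}(I_n)+\tfrac12|I_n|\tanh\theta,\qquad v_n=|I_n|\cosh^{-2}\theta_n ,
\]
where the $\theta_n$ have density $\frac12\cosh^{-2}\theta$ and all the $I_n,\theta_n$ are independent. In these coordinates the density is analytic. For $0\le\Im a\le1$ define the random point $w(a,b)$ by
\[
w_j=b+i\eta,\qquad w_n=\Psi_n(\theta_n+a\beta_n)+i\eta\quad(n\neq j).
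\]
In this strip $|\tanh|<2$ and $\Im\tanh\ge0$. So for $b\in[-K,K]$ these points stay in a compact subset of $\cW\cap(\CC^+)^B$. For $|a|\le1$ we have
\[
\Im\Psi_n(\theta_n+a\beta_n)\ge c\beta_nv_n\Im a,\qquad|\Psi_n(\theta_n+a\beta_n)-\omega_n|\le C\beta_nv_n .
\]
In particular,
\begin{equation}\label{vstar}
s(w(a,b))\ge c\,v_*\Im a,\qquad\text{where } v_*:=[(\beta_nv_n)_n]\le C .
\end{equation}
Shifting the contours in the $\theta_n$ gives, for every $F$ holomorphic on $(\CC^+)^B$,
\begin{equation}\label{shift}
\EE_\eta F=\EE\Big[W(a)\int F(w(a,b))\rho_j(b)\,db\Big],\qquad
W(a)=\prod_{n\ne j}\frac{\cosh^2\theta_n}{\cosh^2(\theta_n+a\beta_n)} .
\end{equation}
Here $\big|\log|W(a)|\big|\le4|a|\sum\beta_n\le C|a|\ell^d$.

The next lemma shows that $v_*$ is rarely small, even after weighting by $\Im F$.

\begin{lemma}\label{lem:tilt}
Let $F\in\cP^0$ and $M=\Im F(w(i/2,i))$. Then
\begin{gather}
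\Im F(w(i/2,b))\le CM/v_*\qquad(b\in[-K,K]),\label{centre}\\
\EE\big[Mv_*^{-p-2}\big]\le C\ell^d\,\eta^{-1}\Im\EE_\eta F.\label{moment}
\end{gather}
\end{lemma}

\begin{proof}
We apply Harnack's inequality, Lemma \ref{lem:harnack}, to $F$ or to $F(\cdot+i\eta\one)$. Its constant does not depend on the number of variables.

By \eqref{vstar}, at $w(i/2,b)$ the variable $w_j$ can move in a disc of radius $cv_*$ without leaving $\Omega$. So replacing $b$ by $b+icv_*/2$ costs a factor $3$. Moving from there to $i$ costs $C/v_*$, which proves \eqref{centre}. Comparing $w(i/2,i)$ with $\omega+i\eta\one$ gives
\begin{equation}\label{EM}
\EE M\le C\eta^{-1}\Im\EE_\eta F.
\end{equation}

Let $S\subset B\setminus\{j\}$ have $Q-1$ elements, and let $\beta=\min_S\beta_n$. We claim that
\begin{equation}\label{claim}
\EE[M;\ v_n<t\text{ for all }n\in S]\le C\beta^{-2}t^{p+3}\,\EE M,\qquad t>0.
\end{equation}
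We may assume $t<1$. Define $\theta_*$ by $e^{-2\theta_*}=\sqrt t$. If $v_n<t$, then either $|\theta_n|>\theta_*$, or $|\theta_n|\le\theta_*$ and $|I_n|<\sqrt t$. One of these alternatives holds on a subset $S'\subset S$ with $r=2p+8$ elements. It suffices to treat each such $S'$.

For the first alternative, substitute $\theta_n\mapsto\theta_n-\theta_*\operatorname{sgn}\theta_n$ for $n\in S'$. Each old density is at most $4\sqrt t$ times the new one. Since $\Psi_n(\theta)$ is the image of $e^{2\theta}$ under an automorphism of $\CC^+$, the value of $M$ changes by a factor at most $C\beta^{-2}e^{2\theta_*}$. The contribution is thus at most $C\beta^{-2}t^{(r-1)/2}\EE M$.

For the second alternative, let $M'$ be obtained from $M$ by setting $w_n=i+i\eta$ for $n\in S'$. It is independent of the variables at $S'$. On the event considered,
\[
M\le C\beta^{-1}t^{-1/2}M'\sum_{n\in S'}|I_n|^{-1}.
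\]
By \eqref{layer} and Markov's inequality, the contribution is at most $C\beta^{-1}t^{(r-2)/2}\EE M'$. With probability at least $c$ we have $|I_n|\ge1/K$ and $|\theta_n|\le1$ for all $n\in S'$, and then $M'\le C\beta^{-1}M$. So $\EE M'\le C\beta^{-1}\EE M$, and \eqref{claim} follows.

If $v_*<t$, then for some $n\in\Lambda_L(j)$ at least $Q-1$ of the shells $S_q(n)$, $q\le Q$, contain a site with $v_{n'}<t\beta_{n'}\le Ct\beta_n$. By \eqref{claim} and a union bound,
\[
\EE[M;\ v_*<t]\le C\sum_n\beta_n^{p+1}t^{p+3}\,\EE M\le C\ell^dt^{p+3}\,\EE M.
\]
Integrating in $t$ and using \eqref{EM} proves \eqref{moment}.
\end{proof}

\begin{theorem}\label{thm:block}
For $F\in\cP^0$ and every $k\ge1$,
\begin{equation}\label{high}
\frac1{k!}|\EE_\eta\partial_j^kF|\le\eta^{-4/3-(k-p)_+}\Im\EE_\eta F.
\end{equation}
For $F\in\cP$,
\begin{equation}\label{first}
|\EE_\eta\partial_jF|\le\frac1{2m^{10}\eta}\Im\EE_\eta F.
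\end{equation}
\end{theorem}

\begin{proof}
At $w(i/2,b)$, apply Carath\'eodory's inequality \eqref{cara} in $w_j$ on a disc of radius $\eta+cv_*$. With \eqref{centre} it gives
\[
\frac1{k!}|\partial_j^kF(w(i/2,b))|\le C\eta^{-(k-p)_+}Mv_*^{-p-1}.
\]
Now \eqref{high} follows from \eqref{shift} with $a=i/2$, together with \eqref{moment} and \eqref{scales}.

For \eqref{first}, let $\sigma=\ell^{-p/2}$ and split $\rho_j=\varrho_1+\varrho_2$, where
\[
\varrho_1(b)=\EE\big[|I_j|^{-1}\min\{1,\sigma^{-1}\operatorname{dist}(b,\RR\setminus I_j)\}\big].
\]
Both parts are non-negative, $\varrho_1$ is Lipschitz with $|\varrho_1'|\le\rho_j/\sigma$ almost everywhere, and $\int\varrho_2\le K\sigma$ by \eqref{layer}. For fixed $(I_n,\theta_n)_{n\ne j}$ and $r=1,2$ put
\[
f_r(a)=\int\partial_jF(w(a,b))\varrho_r(b)\,db,\quad h(a)=\int\Im F(w(a,b))\rho_j(b)\,db,\quad N=\int_{-1}^1h(x)\,dx.
\]
Define $h_2\le h$ like $h$, with $\varrho_2$ in place of $\rho_j$. By \eqref{centre}, $h(i/2)\le CM/v_*$ and $h_2(i/2)\le C\sigma M/v_*$.

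Integration by parts in $b$ gives $|\Im f_1|\le h/\sigma$. By \eqref{classP} and \eqref{vstar}, for $|a|\le1$,
\[
|f_1(a)|\le\frac{Ce^{-cv_*\ell\Im a}}{v_*\Im a}h(a),\qquad|f_2(a)|\le\frac C{v_*\Im a}h_2(a).
\]
Let $y=\ell^{-d}$. Apply \eqref{reflect} to $f_1$, with $\Xi=C/(\sigma v_*)$ and $\tau=cv_*\ell$, and apply \eqref{poisson} to $h_2$. Since $\sigma^{-1}\ell^{-p}=\sigma$, we find
\[
|f_1(iy)|+|f_2(iy)|\le C\sigma Mv_*^{-p-2}+\frac{CN}{\sigma y^2v_*}.
\]
Formula \eqref{shift} for real $a$ shows that $\EE N\le2e^{C\ell^d}\Im\EE_\eta F$. Also $N\le CM/v_*$ by \eqref{poisson}. Hence, by the Cauchy-Schwarz inequality and \eqref{moment},
\[
\EE[N/v_*]\le C(\EE N)^{1/2}\big(\EE[Mv_*^{-3}]\big)^{1/2}\le\eta^{-1/2-o(1)}\Im\EE_\eta F.
\]
Finally use \eqref{shift} for $\partial_jF$ with $a=iy$, where $|W(iy)|\le C$. This yields
\[
|\EE_\eta\partial_jF|\le\big(C\ell^{d-p/2}+\eta^{1/2-o(1)}\big)\eta^{-1}\Im\EE_\eta F.
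\]
Since $m^{10}\le C\ell^{40d^2}$ and $p\ge100d^2$, this implies \eqref{first}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
\emph{Step 1: derivatives along a sublattice.} Number the cosets of $(4L+1)\ZZ^d$ in $\ZZ^d$ by $\nu=1,\dots,m$. Let $U_\nu$ be the sum of the $u_n$ over the $\nu$-th coset. For real $a_0,a_1,\dots,a_m$ put
\[
g(a_0,a_1,\dots,a_m)=\EE\Big\langle\phi,\Big(H^\omega+a_0+i\eta+\sum_{\nu=1}^m(a_\nu+i\eta)U_\nu\Big)^{-1}\phi\Big\rangle.
\]
Let $\epsilon=m^{10}\eta$, and let $k$ be the largest integer with $m^{10k}\le\eta^{2-p}$. We claim that
\begin{equation}\label{deriv}
|\partial_{a_\nu}^kg|\le k!\,\eta^{-2}\epsilon^{-k},\qquad 1\le\nu\le m,
\end{equation}
when all the arguments lie in a given bounded interval. Absorbing them into $H_0$, we may take them to be zero.

For $|\zeta|\le\epsilon$ consider the functional
\[
\cT(\zeta)F=\sum_{r=0}^k\frac{\zeta^r}{r!}\EE_\eta\partial_j^rF .
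\]
By \eqref{high} and the choice of $k$, the terms with $r\ge2$ have total size at most $\eta^{2/3-o(1)}\Im\EE_\eta F$. So \eqref{first} shows that $\cT(\zeta)$ is positive on $\cP$. On $\cP^0$, \eqref{high} still gives $|\cT(\zeta)F-\cT(0)F|\le\eta^{-1/2}\Im\EE_\eta F$. Hence
\[
\cT'(\zeta)=\cT(0)+\eta^{1/2}\big(\cT(\zeta)-\cT(0)\big)
\]
is positive on $\cP^0$.

The blocks centred on the $\nu$-th coset tile $\ZZ^d$, and at most one of their cores meets the support of $\phi$. List them as $B_0,B_1,\dots$, with that block first, and take $F$ from Lemma \ref{lem:tensor}. Apply $\cT(\zeta)$ in $B_1,\dots,B_{n_0}$. In $B_0$ apply $\cT(\zeta)$, $\cT'(\zeta)$ or $\cT(0)$, and call the resulting polynomials $\Phi(\zeta)$, $\Phi_1(\zeta)$ and $\Phi_2(\zeta)$ respectively.

By Lemma \ref{lem:tensor}, $\Phi_1$ and $\Phi_2$ have non-negative imaginary part for $|\zeta|\le\epsilon$. At $\zeta=0$ they are bounded by $1+\eta^{-1}$. Since $\Phi=\Phi_2+\eta^{-1/2}(\Phi_1-\Phi_2)$, inequality \eqref{cara} bounds the coefficient of $\zeta^k$ in $\Phi$ by $\eta^{-2}\epsilon^{-k}$. By the multinomial theorem, this coefficient is the average over the blocks of
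\[
\frac1{k!}\Big(\sum_\alpha\partial_{j_\alpha}\Big)^kF(\omega+i\eta\one)=\pm\ip{\phi}{\mathcal R(U'\mathcal R)^k\phi},
\]
where $\mathcal R=(H^\omega+i\eta+i\eta U)^{-1}$ and $U'=\sum_{\alpha\le n_0}u_{j_\alpha}$. Average over the remaining couplings and let $n_0\to\infty$. Then $U'\to U_\nu$ strongly and boundedly, and \eqref{deriv} follows.

\emph{Step 2: combining the sublattices.} Define
\[
G(a_0,a)=\EE\ip{\phi}{(H^\omega+a_0+aU)^{-1}\phi},\qquad G_\eta(a_0,a)=G(a_0+i\eta,a+i\eta)=g(a_0,a\one).
\]
The function $G$ is holomorphic on $(\CC^+)^2$ and bounded by $1/\Im a_0$. So it has a tempered boundary value $G_0$ on $\RR^2$. The Fourier transform of $G_0$ is supported in $\{\xi_0,\xi\ge0\}$, and $\hat G_\eta=e^{-\eta(\xi_0+\xi)}\hat G_0$.

Apply Lemma \ref{lem:approx} to $g$ in the variables $a_1,\dots,a_m$, with $T=1/(m^3\eta)$, and put $G_\eta^\sharp(a_0,a)=g^\sharp(a_0,a\one)$. This function is bounded by $C/\eta$, and its Fourier transform is supported in $|\xi|\le m^2T=1/(m\eta)$. In \eqref{approx} we use \eqref{deriv} on the unit cube and the trivial bound $|\partial^k_{a_\nu}g|\le k!\,C^k\eta^{-k-1}$ outside it. Since $Ck\le m^2$, we obtain on any given compact subset of $\RR^2$
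\[
|G_\eta-G_\eta^\sharp|\le m\eta^{-2}m^{-5k}+C_rm^2(k/T)^r\eta^{-1}m^{5k}\le\eta^{p/2-4}.
\]
Here we used $m^{5k}\le\eta^{1-p/2}<m^{5k+5}$ and took $r=2p$.

Let $\chi\in C_c^\infty(\RR\times(0,\infty))$ and $\chi_1=e^{\xi_0+\xi}\chi$. Since $m\to\infty$, the Fourier multiplier $\chi_1(\eta D)$ annihilates $G_\eta^\sharp$ for small $\eta$. Its kernel is a Schwartz function at scale $\eta$. Thus, locally uniformly,
\[
\chi(\eta D)G_0=\chi_1(\eta D)(G_\eta-G_\eta^\sharp)=O(\eta^{p/2-4}).
\]
The left side does not depend on $p$, so it is $O(\eta^r)$ for every $r$. Multiplying $\chi$ by monomials gives the same for its derivatives. Hence $\sum_{l\ge0}\chi(2^{-l}D)G_0$ is smooth for every such $\chi$. It follows that the wave front set of $G_0$ contains no direction with $\xi>0$.

\emph{Step 3: the remaining directions.} Let $(a_0,a)$ range over a bounded subset of $\CC^2$, and put $\cL=H^\omega+a_0+aU$. Summing \eqref{uc} over all $n$ gives, for some $c_1>0$,
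\[
2c_1\|\psi\|^2\le\ip{\psi}{U\psi}+\|\cL\psi\|^2 .
\]
Suppose that $(\Im a_0,\Im a)=(y_0,y)$ lies in the cone $\Gamma=\{-c_1y<y_0<2y\}$. Then
\[
\Im\ip{\psi}{\cL\psi}\ge c_1y\|\psi\|^2-y\|\cL\psi\|^2,
\]
and likewise for $-\cL^*$. So $G$ extends holomorphically to these points, with $|G|\le C/y$.

By \cite[Theorem 8.1.6]{H}, if a function is holomorphic in a local wedge over an open convex cone $\Gamma$ and grows at most like a negative power of $|\Im z|$, then every wave front direction of its boundary value lies in the dual cone. Here the dual cone is $\{\xi\ge c_1\xi_0,\ \xi\ge-2\xi_0\}$, and all its non-zero points have $\xi>0$. Together with Step 2 this proves that $G_0\in C^\infty(\RR^2)$.

Finally, $G(\cdot+i\eta,\cdot)$ has Fourier transform $e^{-\eta\xi_0}\hat G_0$, so it also converges to $G_0$. By Stieltjes inversion, for $\chi\in C_c^\infty(\RR)$,
\[
\EE\ip{\phi}{\chi(H^\omega+aU)\phi}=-\frac1\pi\int\chi(E)\Im G_0(-E,a)\,dE
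\]
as distributions in $a$. Both sides are continuous in $a$, so we may set $a=0$.
\end{proof}

\section{The Discrete case}

Consider $h^\omega$ as in \eqref{disc}, with $V_0$ any bounded real potential, and let $\cN$ be the second function in \eqref{ids}.

\begin{theorem}\label{thm:disc}
For every $d\ge1$, Hypothesis \ref{hyp:random} implies that $\cN\in C^\infty(\RR)$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The theorem applies to the uniform distribution on an arbitrarily short interval. For that model with $d\ge3$, the recent preprint \cite{O} reports absolutely continuous spectrum. We use no information on the spectral type.
\item Some assumption on the SSD is necessary, by Halperin's example for the Bernoulli distribution (see \cite{ST}). We do not claim that bounded variation is the weakest one; for $d=1$ rougher distributions are allowed in \cite{ST,CK}.
\item The discrete theorem of \cite{DKM} allows general graphs and free operators $h_0$, which we do not treat. Our conclusion is false in that generality, as the case $h_0=0$ shows.
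\end{enumerate}
\end{remark}

\begin{proof}
We check Hypothesis \ref{hyp:local} for $H_0=\Delta+V_0$, $u=1_{\{0\}}$ and $R=1$. Let $f=(H_0+V)\psi$ and $x\in\Lambda_{2q-1}(n)$. The equation at $x-e_1$ expresses $\psi(x)$, with bounded coefficients, through $f(x-e_1)$ and the values of $\psi$ at points of $\Lambda_{2q+1}(n)$ with smaller first coordinate. Induction on the first coordinate proves \eqref{uc}, even with $\kappa=0$.

For \eqref{flux}, take the imaginary part of $\ip{1_{\Lambda_r(n)}\psi}{(H_0+V)\psi}=0$. The only contributions from $H_0$ come from the edges leaving $\Lambda_r(n)$. This gives \eqref{flux} with a constant depending only on $d$. Now apply Theorem \ref{thm:general} with $\phi=\delta_0$.
\end{proof}

A compactly supported DOS cannot be analytic on $\RR$. For the Gaussian distribution the method does give analyticity.

\begin{theorem}\label{thm:gauss}
Let $d\ge1$, and let the $\omega_n$ be independent centred Gaussian variables with any common positive variance. Then $\cN'$ extends to a bounded holomorphic function on a strip $|\Im E|<\eta$, for some $\eta>0$.
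\end{theorem}

\begin{proof}
We use blocks of fixed size. Let $\ell$ be a large integer independent of $\eta$. In this proof $c,C$ are independent of $\ell,\eta,V_0$, and $C_\ell$ is independent of $\eta,V_0$. Take $\phi=\delta_0$, $L=\ell$, $\cC=\Lambda_\ell(j)$, $\Omega=\cW=(\CC^+)^B$, and
\[
Y=\sum_{n\in B}(\Im w_n)P_n,\qquad s(w)=\min\{1,\min_{n\in B}\Im w_n\}.
\]
Since the constant in \eqref{flux} does not depend on $V$, solutions on $\cC$ satisfy $s\Sigma(r)\le C(\Sigma(r+2)-\Sigma(r))$ for $r+2\le\ell$. So \eqref{shield} holds for all $w\in\Omega$, and \eqref{obs} is not needed. Define $\cP^0$ and $\cP$ with these data. Lemma \ref{lem:tensor} holds with the same proof, on the domain of $h^\omega$. Gaussian integrals are allowed as functionals, because by Lemma \ref{lem:harnack} the functions in $\cP^0$ and their derivatives grow polynomially on $\{\Im w_n\ge\eta\}$.

We need a substitute for Theorem \ref{thm:block}. Let $F\in\cP^0$, normalized so that $\Im\EE_\eta F=1$. Harnack's inequality gives, for $x\in\RR^B$,
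\begin{equation}\label{gharnack}
\Im F(x+i(1+\eta)\one)\le C_\ell\frac{1+|x|^2}{\eta},\qquad\Im F(x+i\eta\one)\le C_\ell\frac{1+|x|^2}{\eta^2}.
\end{equation}
Shift all contours to height $1+\eta$, and use \eqref{cara} with radius $1$. This yields
\begin{equation}\label{ghigh}
\frac1{k!}|\EE_\eta\partial_j^kF|\le C_\ell/\eta\qquad\text{for all }k\ge1.
\end{equation}
The same shift shows that $f(a)=\EE\,\partial_jF(\omega+(a+i\eta)\one)$ extends to an entire function, bounded by $C_\ell/\eta$ for $|a|\le1$.

Now let $F\in\cP$ and put $h(a)=\EE[(1+|\omega_j|)\Im F(\omega+(a+i\eta)\one)]$. Gaussian integration by parts gives $|\Im f|\le Ch$. With \eqref{classP}, Lemma \ref{lem:strip} therefore applies with $\Xi=C$ and $\tau=c_0\ell$. Let $\omega'$ be $\omega$ with $\omega_j$ resampled independently. Comparing $\omega+i(\frac12+\eta)\one$ with $\omega'+i\eta\one$ by Harnack's inequality gives $h(i/2)\le C/\eta$. A real translation of the Gaussian gives
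\[
N\le C_\ell\,\EE\big[e^{C_\ell|\omega|}\Im F(\omega+i\eta\one)\big]\le C_\ell\eta^{-1/4}.
\]
For the last step, split at $|\omega|=(\log(1/\eta))^{2/3}$ and use \eqref{gharnack} on the tail. Inequality \eqref{reflect} with $y=\eta^{1/2}$ and $p=11d$ now gives
\[
|f(0)|\le|f(iy)|+C_\ell y/\eta\le\big(C\ell^{-11d}+C_\ell\eta^{1/4}\big)/\eta .
\]
Choose $\ell$ large and then fix $\eta$ small. Since $m=(4\ell+1)^d$, we obtain \eqref{first}.

With \eqref{ghigh} in place of \eqref{high}, Step 1 of the proof of Theorem \ref{thm:general} gives \eqref{deriv} for every $k\ge1$ and all real arguments. Set $a_0=0$. For large integers $T$, apply Lemma \ref{lem:approx} with $k=\lfloor T\epsilon/(eC)\rfloor$, where $C$ is the absolute constant of that lemma. The approximations $g_T^\sharp$ satisfy $\|g-g_T^\sharp\|_\infty\le C'e^{-c\epsilon T}$, with $c$ absolute and $C'$ independent of $T$.

The function $a\mapsto g_T^\sharp(0,a\one)$ is bounded on $\RR$ and entire of exponential type $m^2T$. For large $\ell$ we have $3m^2\eta<c\epsilon$. So the series $\sum_T(g_{T+1}^\sharp-g_T^\sharp)(0,a\one)$ converges uniformly on $|\Im a|\le3\eta$, by the Phragm\'en-Lindel\"of principle. But $g(0,a\one)=\EE\ip{\delta_0}{(h^\omega+z)^{-1}\delta_0}$ with $z=a+2i\eta$. Thus the averaged Green function has a bounded holomorphic continuation to $\Im z>-\eta$, and Stieltjes inversion finishes the proof.
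\end{proof}

\section{The Continuous case}

We now consider \eqref{cont} on $L^2(\RR^d)$, with $H_0=(-i\nabla+A)^2+V_0$.

\begin{hypothesis}\label{hyp:cont}
\begin{enumerate}
\item The potential $V_0$ is real and bounded. The vector potential $A$ is real and smooth, and the magnetic field $(\partial_kA_l-\partial_lA_k)$ is bounded together with its first derivatives.
\item The function $u\ge0$ is bounded, has compact support, and is bounded below by a positive constant on some ball.
\end{enumerate}
\end{hypothesis}

\begin{theorem}\label{thm:cont}
Let $d\ge1$ and assume Hypotheses \ref{hyp:random} and \ref{hyp:cont}. For every bounded real function $\chi$ of compact support,
\[
\cN(E)=\EE\tr\big(\chi E_{H^\omega}((-\infty,E])\chi\big)
\]
belongs to $C^\infty(\RR)$. In particular, in the ergodic case the IDS and the DOS are infinitely differentiable at every energy.
\end{theorem}

\begin{remark}
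The choice $\chi=\sqrt{u_0}$ gives the function in the continuum theorem of \cite{DKM}. We assume more than that theorem only about the vector potential. Our assumption allows all constant and all smooth periodic magnetic fields. The support of $u$ may be arbitrarily small.
\end{remark}

\begin{proof}
We first check Hypothesis \ref{hyp:local}. Take a smooth cutoff $\vartheta$, with $1_{\Lambda_{r+1/3}(n)}\le\vartheta\le1_{\Lambda_{r+2/3}(n)}$ and $|\nabla\vartheta|\le C$. The imaginary part of $\ip{\vartheta\psi}{(H_0+V)\psi}=0$ gives
\[
\int\vartheta|\Im V||\psi|^2\le C\int_{\operatorname{supp}\nabla\vartheta}|\psi|\,|(-i\nabla+A)\psi| .
\]
Caccioppoli's inequality, whose constant does not depend on $A$, then gives \eqref{flux}.

Suppose that \eqref{uc} fails for some $q$ and $\kappa$. Translate each counterexample to $n=0$ and pass to the radial gauge, in which the vector potentials are bounded in $C^1(\Lambda_{R'}(0))$. We obtain functions $\psi_l$ with $\|\psi_l\|_{\Lambda_1(0)}=1$ and $\|\psi_l\|^2_{\Lambda_{R'}(0)}\le1/\kappa$, for which
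\[
\sum_{n'\in S_q(0)}\ip{\psi_l}{u_{n'}\psi_l}\to0,\qquad|\Delta\psi_l|\le C(|\psi_l|+|\nabla\psi_l|)+|f_l|,\qquad\|f_l\|_{\Lambda_{R'}(0)}\to0.
\]
Here $\Delta$ is the Laplacian. By interior elliptic estimates, a subsequence converges in the open cube, weakly in $H^2_{\rm loc}$ and strongly in $H^1_{\rm loc}$. The limit $\psi$ satisfies $|\Delta\psi|\le C(|\psi|+|\nabla\psi|)$ and vanishes on a ball. By the unique continuation theorem \cite[Theorem 17.2.6]{H}, such a function on a connected open set vanishes identically. This contradicts $\|\psi\|_{\Lambda_1(0)}=1$.

So Theorem \ref{thm:general} applies, and it remains to pass to the trace. Fix a compact interval $J$ and a real $\chi_1\in C_c^\infty$ equal to $1$ on the support of $\chi$. Fix an open cube $\Lambda$ containing the support of $\chi_1$. By polarization, $\EE\ip{\phi'}{E_{H^\omega}(\cdot)\phi}$ has a smooth density for all $\phi,\phi'\in L^2(\Lambda)$. By the closed graph theorem and the uniform boundedness principle, its $C^r(J)$ norm is at most $C_r\|\phi\|\|\phi'\|$.

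Let $(e_k)_{k\in\ZZ^d}$ be the Fourier basis of $L^2(\Lambda)$, and let $g_k$ be the density of $\EE\ip{\chi^2e_k}{E_{H^\omega}(\cdot)\chi_1e_k}$. The $g_k$ are bounded in every $C^r(J)$, uniformly in $k$. Put $P=E_{H^\omega}((-\infty,\max J])$. By the diamagnetic inequality, the kernel of $e^{-H^\omega}$ is bounded by a constant times the free heat kernel. So $1_\Lambda P$ and $1_\Lambda H^\omega P$ have Hilbert-Schmidt norms bounded uniformly in $\omega$. Summing the interior estimate $\|\chi_1\psi\|_{H^1}^2\le C(\|\psi\|_\Lambda^2+\|H^\omega\psi\|_\Lambda^2)$ over an orthonormal basis of the range of $P$, we get
\[
\sum_k(1+|k|)^2\|P\chi_1e_k\|^2\le C,\qquad\text{and also}\qquad\sum_k\|P\chi^2e_k\|^2\le C.
\]
Therefore $d\cN=\sum_kg_k\,dE$ on $J$, and $\sum_k(1+|k|)\|g_k\|_{L^1(J)}<\infty$. By H\"older's inequality, $\sum_k\|g_k\|_{L^1(J)}^{1-\theta}<\infty$ for $0<\theta<1/(d+1)$. The interpolation inequality
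\[
\|g_k\|_{C^r(J)}\le C\|g_k\|_{L^1(J)}^{1-\theta}\|g_k\|^\theta_{C^{r'}(J)},\qquad\theta=\frac{r+1}{r'+1},
\]
with $r'$ large, shows that $\sum g_k$ converges in $C^r(J)$ for every $r$.
\end{proof}

\appendix
\section{Appendix}

The following lemmas use only classical arguments. We give proofs because the dependence of the constants on the number of variables matters above.

\begin{lemma}\label{lem:harnack}
If $F$ is holomorphic on $(\CC^+)^B$ and $\Im F\ge0$, then
\[
\Im F(w)\le\Im F(w')\,\max_{n\in B}\frac{|w_n-\overline{w_n'}|^2}{\Im w_n\,\Im w_n'} .
\]
Each quotient is invariant under automorphisms of $\CC^+$. If $\Phi$ is holomorphic on $\{|\zeta|<r\}$ and $\Im\Phi\ge0$, then
\begin{equation}\label{cara}
|\Phi^{(k)}(0)|/k!\le2r^{-k}\Im\Phi(0),\qquad k\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Map each half-plane onto the unit disc so that $w_n'\mapsto0$ and $w_n\mapsto z_n$. The $n$-th quotient equals $4/(1-|z_n|^2)$. Let $t=\max|z_n|$. Harnack's inequality on the disc $\zeta\mapsto\zeta z/t$ gives the factor $(1+t)/(1-t)\le4/(1-t^2)$. For \eqref{cara}, bound the Fourier coefficients of $\Im\Phi$ on a circle by its mean.
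\end{proof}

\begin{lemma}\label{lem:strip}
Let $h$ be harmonic near the strip $0\le\Im a\le1$, and non-negative and of polynomial growth on it. Put $N=\int_{-1}^1h(x)\,dx$. Then
\begin{equation}\label{poisson}
N\le Ch(i/2),\qquad h(a)\le C\Big(\frac N{\Im a}+h(i/2)\Im a\Big)\quad(|a|\le\tfrac12,\ \Im a>0).
\end{equation}
Let $f$ be holomorphic near the strip, and let $\Xi,\tau>0$. Suppose that $|\Im f|\le\Xi h$ on $[-1,1]$, and that $|f(a)|\le\Xi\,e^{-\tau\Im a}h(a)/\Im a$ for $|a|=\frac12$, $\Im a>0$. Then for every integer $p\ge2$,
\begin{equation}\label{reflect}
|f(iy)|\le C_p\,\Xi\,\big(\tau^{-p}h(i/2)+N/y\big),\qquad0<y\le\tfrac14.
\end{equation}
\end{lemma}

\begin{proof}
At $a=x_0+iy$ the Poisson kernels of the two edges of the strip are
\[
\frac{\sin\pi y}{2(\cosh\pi(x-x_0)\mp\cos\pi y)} .
\]
At $a=i/2$ both equal $1/(2\cosh\pi x)$. For $|a|\le\frac12$ they are at most $C/y$ on the segment $[-1,1]$, and at most $Cy/\cosh\pi x$ on the rest of the boundary. This proves \eqref{poisson}.

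Put $f_0(a)=\frac1\pi\int_{-1}^1\frac{\Im f(x)}{x-a}\,dx$, so that $|f_0(a)|\le\Xi N/\Im a$. The imaginary part of $f-f_0$ tends to zero on $(-1,1)$. Hence $f-f_0$ extends by reflection to a holomorphic function $\tilde f$ on the unit disc. On $|a|=\frac12$, with $t=|\Im a|$, we have $|1-4a^2|=4t$ and, by \eqref{poisson},
\[
|\tilde f(a)|\le C\Xi\big(e^{-\tau t}h(i/2)+N/t^2\big).
\]
So $|(1-4a^2)^p\tilde f(a)|\le C_p\Xi(\tau^{-p}h(i/2)+N)$ on this circle, and hence inside it. Evaluating at $a=iy$ and adding $f_0(iy)$ gives \eqref{reflect}.
\end{proof}

The last lemma is a version of the Bohr-Favard inequality, with a kernel of de la Vall\'ee Poussin type.

\begin{lemma}\label{lem:approx}
Let $m\ge2$ and $T\ge1$. There is a kernel on $\RR^m$, with $L^1$ norm at most $C$ and Fourier transform supported in $[-mT,mT]^m$, with the following property. Let $g$ be bounded with bounded derivatives, and let $g^\sharp$ be its convolution with the kernel. Then for every $k\ge1$,
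\begin{equation}\label{approx}
g-g^\sharp=T^{-k}\sum_{\nu=1}^m\Theta_\nu*\partial_\nu^kg,
\end{equation}
where the measures $\Theta_\nu$ satisfy, for every $r\ge1$,
\[
|\Theta_\nu|(\RR^m)\le C^k,\qquad|\Theta_\nu|\big(\RR^m\setminus[-1,1]^m\big)\le C_r\,C^k\,m\,(k/T)^r .
\]
Here $C$ is absolute and $C_r$ depends only on $r$.
\end{lemma}

\begin{proof}
Write $f_t(x)=tf(tx)$. Choose Schwartz functions $\varphi\ge0$ and $\vartheta$ on $\RR$, with $\int\varphi=1$, $\operatorname{supp}\hat\varphi\subset[-1,1]$, $\operatorname{supp}\hat\vartheta\subset[-2,2]$ and $\hat\vartheta=1$ on $[-1,1]$. Let
\[
\cK=\varphi_m+\vartheta-\varphi_m*\vartheta,\qquad b(x)=1_{(0,\infty)}(x)-\int_{-\infty}^{x/2}\vartheta .
\]
Then $\hat\cK$ is supported in $[-m,m]$ and equals $1$ on $[-1,1]$, and $\|\cK\|_1\le1+C/m$. Also $\hat b(\xi)=1/(i\xi)$ for $|\xi|\ge1$. All absolute moments of $\cK$ and $b$ are bounded uniformly in $m$.

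We use the kernel $\cK_T^{\otimes m}$. In one variable, with $\delta$ the unit mass at $0$,
\[
(\delta-\cK_T)*g=T^{-k}(\delta-\cK_T)*b_T^{*k}*g^{(k)} .
\]
Convolving in one variable after another gives \eqref{approx}, with
\[
\Theta_\nu=\cK_T^{\otimes(\nu-1)}\otimes\big((\delta-\cK_T)*b_T^{*k}\big)\otimes\delta^{\otimes(m-\nu)} .
\]
The first bound follows since $(1+C/m)^m\le e^C$. Outside the unit cube, one of the at most $m+k$ non-trivial factors has its argument larger than $1/(k+1)$ in modulus. Markov's inequality then gives the second bound.
\end{proof}

\end{document}
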